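\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

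\begin{document}

\title{On Zaremba's conjecture for factorable denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantitative form of Zaremba's conjecture gives an asymptotic formula for the number of fractions $b/q$ with all partial quotients at most $M$. For $M$ fixed and large in terms of $\eps$, we prove this formula for all but $O(N^\eps)$ of the multiples $q\le N$ of any given integer $r\ge N^\eps$. In particular it holds, with $O(N^{2\eps})$ exceptions, for the integers $q\le N$ having no prime factor above $q^\eps$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statements of the Main Results}

Each reduced fraction $0<b/q<1$ has a unique continued fraction expansion $[a_1,\dots,a_n]$ with $a_n\ge2$. We call the $a_i$ its {\bf digits}. Fix $M\ge2$, and define the {\bf multiplicity} of $q$ by
$$
R(q):=\#\{0<b<q:\ (b,q)=1,\text{ and every digit of $b/q$ is at most }M\}.
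$$
Zaremba \cite{Zar} conjectured that, for a suitable $M$, one has $R(q)>0$ for all $q\ge2$.

Let $\delta=\delta_M$ be the Hausdorff dimension of the set of reals with all digits at most $M$. Hensley \cite{Hen92} showed that $1-\delta\sim6/(\pi^2M)$. It is also known that $\sum_{q\le N}R(q)\sim C_MN^{2\delta}$ with $C_M>0$; see Theorem \ref{thm:CV}. Sharing this total among the denominators in proportion to $\varphi(q)$ suggests the main term
$$
R_0(q):=2\delta\,C_M\,\zeta(2)\,\varphi(q)\,q^{2\delta-2}.
$$

\begin{conj}[cf.\ Hensley \cite{Hen96}, Cohen \cite{Coh}]\label{conj}
For every sufficiently large $M$, we have $R(q)\sim R_0(q)$ as $q\to\infty$.
\end{conj}

Bourgain and Kontorovich \cite{BK} proved for $M\ge50$ that $R(q)\gg q^{2\delta-1.001}$, with at most $O(N^{1-c/\log\log N})$ exceptions $q\le N$. Following work of Frolenkov and Kan \cite{FK}, density one was reached for $M=5$ by Huang \cite{Hua} and for $M=4$ by Kan \cite{Kan}. The counting theorem of Magee, Oh and Winter \cite{MOW} reduces the exceptional set to $O(N^{1-c})$ for a small $c>0$.

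Recent preprints of Shkredov \cite{Shk26} and Zhang \cite{Zha} announce that $R(q)>0$ for every $q\ge2$ when $M$ is very large. The accompanying lower bound \cite[Theorem 8]{Shk26} is smaller than $R_0(q)$ by a power of $q$, and the correct order is posed there as a problem.

We obtain the full asymptotic, with an exceptional set of arbitrarily small exponent, for denominators having a factor of moderate size. Call $q$ {\bf exceptional} if
$$
\left|\frac{R(q)}{R_0(q)}-1\right|>q^{-1/\sqrt M}.
$$

\begin{thm}\label{thm:main}
Let $0<\theta<\eps$, and let $M$ be sufficiently large in terms of $\theta$. Then only $O(N^{2\eps})$ exceptional integers $q\le N$ have a divisor in $[q^\theta,q^\eps]$. In particular, for $M$ large in terms of $\eps$, the formula
$$
R(q)=R_0(q)\big(1+O(q^{-1/\sqrt M})\big)
$$
holds for all but $O(N^{2\eps})$ of the integers $q\le N$ whose prime factors are at most $q^\eps$.
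\end{thm}

This is a consequence of a statement about one divisor at a time.

\begin{thm}\label{thm:mainr}
For each $\eps>0$ there is an $M_0(\eps)$ with the following property. If $M\ge M_0(\eps)$, then for all $N\ge2$ and every integer $r\ge N^\eps$,
$$
\#\{q\le N:\ r\mid q,\ q\text{ is exceptional}\}\ll N^\eps .
$$
The implied constant depends only on $\eps$ and $M$.
\end{thm}

\begin{rmk}
By the sieve, the integers $q$ with no divisor in $[q^\theta,q^\eps]$ have upper density $O(\theta/\eps)$. So on an explicit set of density as close to one as we please, the exponent $1-c$ of the exceptional set drops to $2\eps$, and the lower bound for $R(q)$ becomes an asymptotic formula with a power saving. Throughout, $M$ is independent of $q$.
\end{rmk}

\begin{rmk}
The ``modular'' form of Zaremba's conjecture asks for one small multiple of a given modulus with $R>0$. For a prime $p$, Moshchevitin and Shkredov \cite{MS} found one of size $O(p^{30})$, and Shkredov \cite{Shk20} one of size $O(p^{1+\eps})$, with $M$ depending on $\eps$. Theorem \ref{thm:mainr} applies to every $r$. It shows that among the multiples of $r$ up to $r^{1/\eps}$, all but $O(r^\eps)$ have the predicted multiplicity, once $M$ is large in terms of $\eps$.
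\end{rmk}

\begin{rmk}
We do not prove Conjecture \ref{conj}. The argument needs $N^\eps$ denominators to average over, and it needs the divisor $r$, so it says nothing about prime $q$. We have not computed $M_0(\eps)$.
\end{rmk}

\subsection{Reformulation and Known Inputs}

Let $G=\SL_2(\R)$, and let $X=G/\SL_2(\Z)$ be the space of unimodular lattices. Haar measure is normalized so that $X$ has mass one. Set
$$
g_t:=\sm{e^{-t}}00{e^t},\qquad n^+(s):=\sm10s1,\qquad n^-(s):=\sm1s01,\qquad \Lambda(\xi):=n^+(\xi)\Z^2 .
$$
The digits of $b/q$ are encoded by the path $g_t\Lambda(b/q)$, $0\le t\le\log q$. If $bc\equiv-1\pmod q$, then
\begin{equation}\label{eq:bruhat}
n^-(c/q)\,g_{\log q}\,n^+(b/q)=\sm *cbq\in\SL_2(\Z),
\end{equation}
and therefore
\begin{equation}\label{eq:reverse}
g_t\Lambda(b/q)=g_{t-\log q}\,n^-(-c/q)\Z^2 .
\end{equation}
Up to a signed permutation of coordinates, this lattice is $g_{\log q-t}\Lambda(\|c/q\|)$. Here $\|\cdot\|$ is the distance to the nearest integer.

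We use the exponential mixing of $g_t$ on $X$ \cite{Rat}, the uniform spectral gap for congruence quotients of $\SL_2(\Z)$ that follows from Selberg's theorem \cite{Sel}, and the next three results.

\begin{thm}[Cesaratto--Vall\'ee {\cite[Theorem 1]{CV}}]\label{thm:CV}
There is an absolute $\kappa>0$ such that, for all large $M$,
$\sum_{q\le N}R(q)=C_MN^{2\delta}(1+O(N^{-\kappa}))$.
\end{thm}

\begin{thm}[Zhang {\cite[Theorem 3.6]{Zha}}]\label{thm:Z}
There is an absolute $\kappa>0$ such that the following holds. Fix a small $\tau>0$, let $H\asymp q^\tau$ be an integer, and let $A,B\subset\Z/q\Z$ be disjoint unions of intervals of length $H$. Then
$$
\#\{(a,b,j)\in A\times B\times[1,H]:(a+2j)(b+2j)\equiv1\ (q)\}
=\frac{\varphi(q)}{q^2}|A||B|H+O_\tau(qH^{1-\kappa}).
$$
\end{thm}

This estimate rests on the Bourgain--Gamburd method \cite{BG}; for prime $q$ it is \cite[Lemma 4]{MMS}. It is our only input from the preprints \cite{Shk26,Zha}. In particular, we do not use their proof of Zaremba's conjecture.

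\begin{thm}[Einsiedler--Margulis--Venkatesh {\cite[Theorem 1.3]{EMV}}]\label{thm:EMV}
Embed $G$ diagonally in $G^n$. There are constants $\kappa,V_0>0$ and a Sobolev norm $\mathcal S$ on $X^n$, depending only on $n$, with the following property. For each periodic orbit $G\mathbf x\subset X^n$ and each $V\ge V_0$, there is an intermediate group $G\subset S\subset G^n$ such that $S\mathbf x$ is periodic of volume at most $V$, and
$$
\Big|\int\Phi\,d\mu_{G\mathbf x}-\int\Phi\,d\mu_{S\mathbf x}\Big|\le V^{-\kappa}\mathcal S(\Phi)\qquad(\Phi\in C_c^\infty(X^n)).
$$
\end{thm}

Here the measures are the invariant probability measures, and $\mathcal S$ involves finitely many derivatives weighted by a fixed power of the height in the cusp.

\subsection{An Overview of the Argument}

The first half of the expansion of $b/q$ is read from the position of $b/q$ on the circle, and the second half from that of $c/q$. As in Moshchevitin--Murphy--Shkredov \cite{MMS}, suppose that the digits in a window around the midpoint are left unrestricted. Then Theorem \ref{thm:Z} makes the two halves independent, with a power saving. This saving beats the density $q^{2\delta-2}$ when $M$ is large. The task is to show that restricting the digits in the window has the expected effect.

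Suppose that this fails on a set $\cE$ of $N^\eps$ multiples of $r$. Choose $q\in\cE$ and $b$ at random, and cut the expansion of $b/q$ into three words $u,z,v$, where $z$ is a short word covering the window. We combine three observations.

First, the average over $\cE$ makes slightly more than half of the expansion equidistributed. So $z$ is roughly independent of $u$, and also of $v$, although it is not independent of the pair.

Second, the fractions $b/q+j/r$ have the same denominator $q$ whenever they are reduced. Their paths are Hecke translates of one another, so the same three words describe all of them. The average of our error term over $j$ is thus a matrix coefficient $\langle Z(z)\ba(u),\bb(v)\rangle$. Exploiting the fibre over a divisor is in the spirit of the $q$-analogue of van der Corput's method \cite{HB}.

Third, high tensor powers of the operators $Z(z)$ enlarge subspaces, much as a dimension expander does \cite{LZ}. If the matrix coefficient were large, the independence of $z$ and $u$ would force the vectors $\bb(v)^{\otimes k}$ to span many more dimensions than the $\ba(u)^{\otimes k}$. The independence of $z$ and $v$ would force the reverse. This contradiction takes the place of the minor arc estimates in \cite{BK}.

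\subsection{Outline}

In \S\ref{sec:local} we detect large digits by a smooth function on $X$. The main term is extracted in \S\ref{sec:main}, and the comparison of dimensions is made precise in \S\ref{sec:rank}. We construct $\ba$, $\bb$ and $Z$ in \S\ref{sec:constr}, and prove the theorems in \S\ref{sec:proofs}. The proof of the required bound for $Z$ is deferred to \S\ref{sec:op}.

\subsection*{Notation}
We may assume $\eps\le1/10$. We take $M$ large in terms of $\eps$, and then $N$ large in terms of $M$. Implied constants may depend on $\eps$ and $M$, except that those in exponents, and those in bounds displaying $M$, are independent of $M$. We write $B(s):=\{p\in G:\|p-I\|\le s\}$, using the operator norm. A function $\Phi$ on $X$ is $A$-Lipschitz along a subgroup if $|\Phi(px)-\Phi(x)|\le A\|p-I\|$ for $p$ near $I$ in that subgroup.

\section{Detecting Large Digits}\label{sec:local}

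Let $\xi\in\R/\Z=[0,1)$ have digits $a_i$ and convergents $p_i/q_i$. If $\xi$ is rational, append a final digit $\infty$. The digit $a_i$ {\bf occupies} the time interval $[\log q_{i-1},\log q_i]$. We call $\xi$ {\bf thin on} a set of times if every digit whose interval meets that set is at most $M$. Thus $R(q)$ counts the $b/q$ that are thin on $[0,\log q)$.

Passing from $b/q$ to $\|c/q\|$ reverses the digits. It reflects their intervals by $t\mapsto\log q-t$, up to an error of at most $\log2$.

Set $T:=20\log M$ and $B_M:=B(M^{-3})$.

\begin{lem}\label{lem:local}
There is a smooth, compactly supported $w:X\to[0,1]$, invariant under signed permutations of coordinates, with $\int(1-w)\ll1/M$, such that the following hold for $t\ge T$.
\begin{enumerate}
\item[(i)] If $\xi$ is thin on $[t-T,t+T]$, then $w=1$ on $B_Mg_t\Lambda(\xi)$.
\item[(ii)] Suppose that each subinterval of $[t-T,t+T]$ of length $2$ contains an $s$ for which $w$ is not identically zero on $B_Mg_s\Lambda(\xi)$. Then $\xi$ is thin at time $t$.
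\item[(iii)] If $\xi$ is thin on $[0,t]$ and $\|\xi-\xi'\|\le e^{-2t}$, then $\xi'$ is thin on $[0,t-T]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cB\subset X$ consist of two kinds of lattices. The first kind has a nonzero vector of length at most $1/M$. The second has a basis $v,v'$ with $e^{-2}\le|v_1/v_2|\le e^2$, for which the closed interval between $v_1'/v_1$ and $v_2'/v_2$ contains at least $M+2$ integers. This count does not depend on the choice of $v'$. The interval has length $1/|v_1v_2|$, so each lattice in $\cB$ has a vector of length $O(M^{-1/2})$. Choose $w$ to be $0$ on $B(2M^{-3})\cB$ and $1$ outside $B(4M^{-3})\cB$. The preliminary assertions follow.

For $v=g_t(q_{i-1},q_{i-1}\xi-p_{i-1})$, with $v'$ the corresponding vector for the preceding convergent, the interval is $[-a_i-\beta,\alpha]$. Here $\alpha=[a_{i-1},\dots,a_1]$ and $\beta=[a_{i+1},\dots]$.

For (ii), suppose that a digit $a_i>M$ occupies time $t$. If $a_i\le M^{10}$, the path lies in $\cB$ for one unit of time on either side of the moment when $|v_1|=|v_2|$. If $a_i>M^{10}$, then $|v|\le1/M$ throughout the interval of $a_i$, except within $\log2M$ of its ends. Either case contradicts the hypothesis.

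For (i), suppose that $pg_t\Lambda(\xi)\in\cB$ with $\|p-I\|\ll M^{-3}$. By Legendre's criterion, the short primitive vector is $\pm pv$, where $v$ is as above and $a_i$ occupies time $t$. The digits $a_{i-2},\dots,a_{i+2}$ are at most $M$. Hence $|v_1v_2|\ge1/(M+2)$, which excludes the first kind, and $\alpha,\beta\le1-1/(M+2)$. The matrix $p$ moves the endpoints of $[-a_i-\beta,\alpha]$ by $O(M^{-2})$. So the new interval contains at most $M+1$ integers, which excludes the second kind.

For (iii), let $i$ be the last index with $q_{i-1}\le e^{t-T}$. Then $a_1,\dots,a_{i+3}\le M$. So $\xi$ is at distance at least $(M+2)^{-1}(2q_i)^{-2}>e^{-2t}$ from the endpoints of its $i$-th cylinder.
\end{proof}

\section{The Main Term}\label{sec:main}

From now on $N/2<q\le N$. Set
\begin{equation}\label{eq:params}
t_0:=\tfrac12\log N,\qquad t_1:=\log q-t_0,\qquad h:=\lfloor M^{-1/3}\log N\rfloor,\qquad \rr:=e^{-\kappa_0h},
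\end{equation}
where $\kappa_0>0$ is a sufficiently small absolute constant. With products over integers $t$, define
$$
F(x):=\prod_{|t|\le h}w(g_tx),\qquad
f_s(\xi):=\mathbf 1_{\{\xi\text{ is thin on }[0,s-2h]\}}\prod_{h<t\le3h}w(g_{s-t}\Lambda(\xi)).
$$
Lemma \ref{lem:local} and \eqref{eq:reverse} give
\begin{equation}\label{eq:R}
R(q)=\sum_{bc\equiv-1\,(q)}f_{t_0}(b/q)\,F(g_{t_0}\Lambda(b/q))\,f_{t_1}(\|c/q\|).
\end{equation}
If $f_s(\xi)\ne0$, then by parts (ii) and (iii) of the lemma the indicator equals $1$ within distance $e^{-2(s-h)}$ of $\xi$. Hence $f_s$ is Lipschitz with constant $O(e^{2(s-h)})$.

\subsection{Opening the Window}

Let $\omega$ be a smooth probability density on $B(\rr)$ whose derivatives of order $m$ are $O_m(\rr^{-3-m})$. Put $\omega(x,x'):=\sum_{px=x'}\omega(p)$, the kernel of the associated smoothing operator on $X$. We replace $F$ by
$$
F^\flat(x):=\int_X\omega(g_{-h}x',g_{-h}x)\,F(x')\,\omega(g_hx',g_hx)\,dx',
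$$
which sees the path only at the two ends of the window.

\begin{lem}\label{lem:centre}
We have $0\le F^\flat\le2$. Let $|U^\pm|\le1$. Suppose that $U^-$ is $O(\log N)$-Lipschitz along the lower triangular group, and $U^+$ along the upper triangular group. Then
$$
\int_XU^-(g_{-h}x)\,(F-F^\flat)(x)\,U^+(g_hx)\,dx\ll\rr\log N .
$$
\end{lem}

\begin{proof}
Let $|\Phi|,|\Phi'|\le1$, with $\Phi$ being $A$-Lipschitz along the lower triangular group and $\Phi'$ being $A$-Lipschitz along $n^-$. For small $s$, factor $p\in B(s)$ as a lower triangular matrix times $n^-(y)$. By invariance of the measure,
$$
\int\Phi(px)\Phi'(x)\,dx=\int\Phi(x)\Phi'(n^-(-y)x)\,dx+O(As)=\int\Phi\Phi'+O(As).
$$
So $\Phi$ may be smoothed at scale $s$ at a cost of $O(As)$. The same holds with upper and lower interchanged.

Recall that $g_t$ contracts $n^-$ as $t$ increases and $n^+$ as $t$ decreases. Apply the observation first to $U^+$ and then to $U^-$. Writing $\tilde U^\pm$ for their smoothings by $\omega$, we get
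\begin{equation}\label{eq:smooth}
\int U^-(g_{-h}x)F(x)U^+(g_hx)\,dx=\int\tilde U^-(g_{-h}x)F(x)\tilde U^+(g_hx)\,dx+O(\rr\log N).
\end{equation}

Now let $|\Phi^\pm|\le1$ be $A$-Lipschitz along the same two groups, with $A\ge1$. Smooth both at scale $e^{-\kappa_1h}$, for a small absolute $\kappa_1>0$, and apply exponential mixing. This gives
\begin{equation}\label{eq:mix}
\int\Phi^-(g_{-h}x)\Phi^+(g_hx)\,dx=\int\Phi^-\int\Phi^++O(Ae^{-\kappa_1h}).
\end{equation}
Use \eqref{eq:mix} for the functions $U^\pm(\cdot)\,\omega(g_{\pm h}x',\cdot)$, suitably normalized, and integrate against $F(x')$. The error is $O(\rr^{-7}e^{-\kappa_1h})=O(\rr)$. So \eqref{eq:smooth} remains true with $F^\flat$ in place of $F$ on the left, which proves the estimate. Finally, $F\le1$ and \eqref{eq:mix} give $F^\flat\le1+O(\rr)$.
\end{proof}

\subsection{Evaluation}

Let $R^\flat(q)$ be the right side of \eqref{eq:R} with $F$ replaced by $F^\flat$.

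\begin{prop}\label{prop:main}
For every $N/2<q\le N$, we have $R^\flat(q)=R_0(q)+O(\rr\,\varphi(q))$.
\end{prop}

\begin{proof}
Let $H=\lfloor e^{h/2}\rfloor$, and let $f,f':\R/\Z\to[0,1]$ have Lipschitz constant at most $q/H^2$. They vary by $O(1/H)$ over $3H$ consecutive multiples of $1/q$. Approximate them by step functions and apply Theorem \ref{thm:Z} to the level sets. Taking $\kappa\le1$, we obtain
$$
\sum_{bc\equiv-1\,(q)}f(b/q)f'(c/q)=\varphi(q)\int f\int f'+O(qH^{-\kappa}).
$$
By \eqref{eq:reverse}, $R^\flat(q)$ is the integral against $F(x)\,dx$ of such sums, for the functions
$$
f_{t_0}(\xi)\,\omega\big(g_{-h}x,g_{t_0-h}\Lambda(\xi)\big)\quad\text{and}\quad
f_{t_1}(\|\xi'\|)\,\omega\big(g_hx,g_{h-t_1}n^-(-\xi')\Z^2\big).
$$
These have size $O(\rr^{-3})$ and Lipschitz constant $O(\rr^{-4}Ne^{-2h})$. Since $\kappa_0$ is small, we get $R^\flat(q)/\varphi(q)=\Theta+O(\rr)$. Here $\Theta$ is the integral over $x,\xi,\xi'$ of $F(x)$ times the two displayed functions.

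We unfold $\Theta$. Put $x=g_hp^{-1}g_{t_0-h}\Lambda(\xi)$, which turns the first kernel into $\omega(p)\,dp$. The second kernel is the sum of $\omega(p')$ over $\gamma\in\SL_2(\Z)$, where
$$
p'g_{2h}p^{-1}=g_{h-t_1}n^-(-\xi')\,\gamma\, n^+(-\xi)g_{h-t_0}.
$$
Write $\gamma=\sm *cbd$. By \eqref{eq:bruhat}, the right side equals $n^-(s')g_{2h+\lambda}n^+(s)$, with
$$
\lambda=\log(d/q),\qquad s=e^{2(t_0-h)}(b/d-\xi),\qquad s'=e^{2(t_1-h)}(c/d-\xi').
$$
Since $p,p'\in B(\rr)$, all three are $O(\rr)$. Hence each lattice at which $w$ is evaluated in $f_{t_0}(\xi)F(x)f_{t_1}(\|\xi'\|)$ is within $O(\rr)$ of the corresponding lattice $g_{t_0+t}\Lambda(b/d)$. By Lemma \ref{lem:local}, this product is $1$ if $b/d$ is counted by $R(d)$, and $0$ otherwise. Thus $\Theta=\sum_dW(d)R(d)$, where
$$
W(d):=\frac{e^{4h}}{q^2}\iiint\omega(p)\,\omega\big(n^-(s')g_{2h+\lambda}n^+(s)\,p\,g_{-2h}\big)\,dp\,ds\,ds' .
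$$
The function $W$ is nonnegative, is supported on $d=q(1+O(\rr))$, and has $W'\ll e^{O(h)}q^{-3}$. In the coordinates $n^-(s')g_\tau n^+(s)$, our Haar measure is $\zeta(2)^{-1}e^{2\tau}ds'\,d\tau\,ds$. Therefore $\int W(y)y\,dy=\zeta(2)$. Partial summation with Theorem \ref{thm:CV} now gives
$$
\Theta=2\delta C_M\zeta(2)q^{2\delta-2}+O(\rr+e^{O(h)}N^{-\kappa}).
$$
The last error term is $O(\rr)$ for $M$ large.
\end{proof}

It remains to estimate the difference
\begin{equation}\label{eq:diff}
R(q)-R^\flat(q)=\sum_{(b,q)=1}\chi(b/q)\,\Delta(g_{t_0}\Lambda(b/q)).
\end{equation}
Here $\chi(b/q)$ is the product of the two indicators in \eqref{eq:R}, and
$$
\Delta(x):=(F-F^\flat)(x)\prod_{h<|t|\le3h}w(g_tx).
$$
We have $|\Delta|\le2$. Also $\Delta$ is $O(e^{7h})$-Lipschitz along $G$, and $O(\rr^{-7})$-Lipschitz along the diagonal group.

\section{A Comparison of Ranks}\label{sec:rank}

Let $u,z,v$ be independent discrete random variables, with $u$ and $v$ taking at most $n\ge2$ values each. Let $\ba(u),\bb(v)$ be vectors of norm at most $1$ in a finite-dimensional real Hilbert space, and let $Z(z)$ be operators of norm at most $C$. Put $C_\ba:=\E\,\ba\ba^*$ and $C_\bb:=\E\,\bb\bb^*$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

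\begin{lem}\label{lem:rank}
Suppose that for all symmetric $0\le A\le C_\ba$ and $0\le A'\le C_\bb$,
\begin{equation}\label{eq:hyp}
\E\,\tr(A'ZAZ^*)\le\lambda\|A\|_2\|A'\|_2+n^{-4}.
\end{equation}
Let $\nu$ be any measure of mass at most $1$ on triples $(u,z,v)$. Suppose that its $(u,z)$ and $(z,v)$ marginals are at most $K$ times the corresponding product laws. Then
$$
\int|\langle Z\ba,\bb\rangle|\,d\nu\ll K^{1/2}\Big((\lambda+n^{-2})^{1/2}\log^2n+Cn^{-1/2}\Big),
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
For $1\le2^i\le n^2$, let $P_i$ and $P_i'$ be the spectral projections of $C_\ba$ and $C_\bb$ for the interval $(2^{-i-1},2^{-i}]$. Both matrices have rank at most $n$. So the parts of $\ba$ and $\bb$ missed by these projections have mean square at most $1/n$. They contribute $O(C(K/n)^{1/2})$.

Set $A_i=P_iC_\ba$ and $A_j'=P_j'C_\bb$. Then $P_i\le2^{i+1}A_i$, and $\|A_i\|_2^2\le2^{-i}$ because $\tr C_\ba\le1$. The same holds for $P'_j$ and $A_j'$. If $j\le i$, we use the $(u,z)$ marginal:
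\begin{align*}
\Big(\int|\langle ZP_i\ba,P_j'\bb\rangle|\,d\nu\Big)^2&\le K\,\E\|P_j'ZP_i\ba\|^2=K\,\E\tr(P_j'ZA_iZ^*)\\
&\le K2^{j+1}\big(\lambda2^{-(i+j)/2}+n^{-4}\big)\le2K(\lambda+n^{-2}).
\end{align*}
If $j>i$, the same bound follows from the $(z,v)$ marginal, by estimating $\E\|P_iZ^*P_j'\bb\|^2$. Now sum over $i$ and $j$.
\end{proof}

\section{Construction of the Matrix Coefficient}\label{sec:constr}

Fix $r\ge N^\eps$, and a set $\cE\subset(N/2,N]$ consisting of $\lceil N^\eps\rceil$ multiples of $r$.

\subsection{Words and Fibres}

Let $m_a=\sm011a$, and let $\cG$ be the monoid of products of an even number of the $m_a$, $a\ge1$. For $y=\sm *bcd\in\cG$, set
$$
d(y):=d,\qquad\alpha(y):=c/d,\qquad\beta(y):=b/d .
$$
The map $\beta$ is a bijection from $\cG\setminus\{I\}$ to the rationals in $(0,1)$. We have $d(y)d(y')\le d(yy')\le2d(y)d(y')$. The numbers $\beta(yy')$ lie in the cylinder of $y$, which has length
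$$
\mu(y):=\frac1{d(c+d)}\in[\tfrac12d^{-2},d^{-2}].
$$
Likewise the numbers $\alpha(y'y)$ lie in the cylinder of the transpose of $y$.

For $j$ mod $r$, put $L_j:=n^-(-j/r)\Z^2$ and $L_j':=n^+(j/r)\Z^2$. Direct multiplication shows that, for $\gamma=yy'$,
\begin{equation}\label{eq:frame}
g_{\log d(y)}\begin{pmatrix}0&1\\-1&\beta(\gamma)\end{pmatrix}y=p(\alpha(y),\beta(y')),\qquad
p(\alpha,\beta):=\begin{pmatrix}\alpha&1\\\frac{-1}{1+\alpha\beta}&\frac\beta{1+\alpha\beta}\end{pmatrix}.
\end{equation}
Consequently
\begin{equation}\label{eq:nbr}
g_{\log d(y)}\Lambda(\beta(\gamma)+j/r)=p(\alpha(y),\beta(y'))\,y^{-1}L_j .
\end{equation}
For arguments in $[0,1]$ we also have, with an absolute constant,
\begin{equation}\label{eq:approx}
g_t\,p(\alpha',\beta')p(\alpha,\beta)^{-1}g_{-t}=I+O\big((1+e^{-2t})|\alpha-\alpha'|+(1+e^{2t})|\beta-\beta'|\big).
\end{equation}

The hypothesis $r\mid q$ enters through the following observation.

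\begin{lem}\label{lem:fibre}
Let $\gamma=\sm *bcq\in\cG$ with $r\mid q$. Then $\gamma^{-1}L_j=L'_{j'}$ if and only if
$$
(b+jq/r)(c+j'q/r)\equiv-1\pmod q .
$$
For given $j$, this has one solution $j'$ mod $r$ if $(b+jq/r,q)=1$, and none otherwise.
\end{lem}

\begin{proof}
The lattices agree exactly when $n^-(j/r)\gamma n^+(j'/r)$ is integral. This matrix has determinant one and entries $b+jq/r$, $c+j'q/r$ and $q$, so the congruence expresses integrality of the remaining entry. For the last assertion, note that $-(b+jq/r)^{-1}\equiv c$ modulo $q/r$.
\end{proof}

For commensurable $L,L'\in X$, let $D(L,L'):=[L:L\cap L']$. This quantity is symmetric, $G$-invariant and submultiplicative. Both $D(L_j,L_{j'})$ and $D(L_j',L_{j'}')$ equal the denominator of $(j-j')/r$. Set
$$
V:=r^{1/8},\qquad\cL:=\{L\in X:\ rL\subset\Z^2,\ D(L,\Z^2)>V\}.
$$
The group $\SL_2(\Z)$ acts on the finite set $\cL$ through $\SL_2(\Z/r^2\Z)$.

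For $\beta(\gamma)=b/q$ with $q\in\cE$, define
$$
\Psi(\gamma):=\frac1r\sum_{\substack{j\bmod r,\ L_j\in\cL\\(b+jq/r,\,q)=1}}\chi(\xi_j)\,\Delta(g_{t_0}\Lambda(\xi_j)),\qquad\xi_j:=\frac bq+\frac jr .
$$
Let $\nu$ be the law of $\gamma$ when $q\in\cE$, and then $b\in(\Z/q\Z)^\times$, are chosen uniformly. At most $V^2$ values of $j$ have $L_j\notin\cL$. So on summing $r\Psi$ over $b$, each term of \eqref{eq:diff} appears $\varphi(q)/\varphi(q/r)+O(V^2)$ times. Since $\varphi(q)/\varphi(q/r)\ge\varphi(r)\gg r/\log N$, we obtain
\begin{equation}\label{eq:toPsi}
\frac1{|\cE|}\sum_{q\in\cE}\frac{|R(q)-R^\flat(q)|}{\varphi(q)}\ll\log N\Big(\int|\Psi|\,d\nu+r^{-3/4}\Big).
\end{equation}

\subsection{Typical Words}

Set $\ell:=2\lceil200\log M\rceil$ and $J:=\lceil\log(1/\rr)\rceil$. A {\bf block} is a word of $\ell$ digits. Every block has $d\ge2^{\ell/2}\ge e^{4T}$, and $\mu$ is a probability measure on blocks. Under Lebesgue measure, a digit equals $a$ with conditional probability $O(a^{-2})$, given the earlier digits. So for an absolute constant $C_0$,
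\begin{equation}\label{eq:moment}
\sum_{y\text{ with }n\text{ digits}}\mu(y)\,d(y)^{1/2}\le C_0^n .
\end{equation}
Note that $J\ell\ll M^{-1/3}\log M\log N$. Thus $e^{O(J\ell)}$ is less than any prescribed power of $N$, once $M$ is large.

Cut $\gamma$ into blocks from the left, and let $z_0$ be the first block at whose end the denominator is at least $\sqrt N$. Write
$$
\gamma=uzv,\qquad z=z_{-4J}\cdots z_{4J+1},\qquad\gamma_i:=uz_{-4J}\cdots z_i,\qquad s_i:=\log d(\gamma_i).
$$
Divide $[0,1]$ into $\lceil N^{1+\eps}\rceil$ equal intervals $I$. Call $I$ {\bf heavy} if $\nu(\beta(\gamma)\in I)>\rr^{-1}|I|$. We say that $\gamma$ is {\bf typical} if
\begin{enumerate}
\item[(a)] neither $\alpha(\gamma)$ nor $\beta(\gamma)$ lies in a heavy interval, and
\item[(b)] the above decomposition exists, every $d(z_i)\le\rr^{-4}$, and $d(z)\le N^{\eps/10}$.
\end{enumerate}
Let $\nu'$ be the restriction of $\nu$ to typical words.

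\begin{lem}\label{lem:typical}
The atypical words have $\nu$-measure $O(\rr\log^2N)$. Moreover the marginals of $\nu'$ satisfy
$$
\nu'(u,z)\ll\rr^{-1}d(uz)^{-2},\qquad\nu'(z,v)\ll\rr^{-1}d(zv)^{-2}.
$$
\end{lem}

\begin{proof}
For $q\ne q'$, the integer $bq'-b'q$ is a nonzero multiple of $(q,q')$, and takes each value at most $(q,q')$ times. So $O(N^{1-\eps})$ pairs $b/q,b'/q'$ share an interval. Summing over $q,q'\in\cE$ and including the diagonal gives
$$
\sum_I\nu(\beta(\gamma)\in I)^2\ll N^{-1-\eps}\log^2N.
$$
Since $\alpha(\gamma)$ and $\beta(\gamma)$ have the same law, (a) fails with probability $O(\rr\log^2N)$.

Condition (b) also makes sense for a real number. We have $\mu(yy')\le4\mu(y)\mu(y')$ and $\sum_{d(y)\le N}\mu(y)\ll\log N$. So by \eqref{eq:moment}, condition (b) fails on a set of Lebesgue measure
$$
\ll\log N\,\big(\rr^2+N^{-\eps/20}e^{O(J\ell)}\big)\ll\rr^2\log N .
$$
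The complement of this set is a union of cylinders with $d(uz)\le2N^{1/2+\eps/10}$. These have $O(N^{1+\eps/5})$ endpoints in all. Hence the intervals $I$ not contained in one of these cylinders have total length $O(\rr^2\log N)$. So the words satisfying (a) but not (b) have measure $O(\rr\log N)$.

For typical $\gamma$ we have $d(u)\gg N^{1/2-\eps/10}$, and therefore $d(zv)\ll N^{1/2+\eps/10}$. Thus $d(uz)^{-2}$ and $d(zv)^{-2}$ both exceed $|I|$. The bounds on the marginals now follow from (a).
\end{proof}

\subsection{Separating the Variables}

The {\bf class} of a typical word consists of the four blocks $z_{-4J}$, $z_{-4J+1}$, $z_{4J}$, $z_{4J+1}$, together with the number $\sigma$ obtained by rounding $s_0-t_0$ down to a multiple of $\rr^8$. We have $0\le\sigma\le h$, so there are $O(\rr^{-41})$ classes. Fix one of them.

The word $z$ carries a lattice $L^{(0)}\in X$ along a sequence of lattices, by the rule $L^{(i)}=z_i^{-1}L^{(i-1)}$. Define
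\begin{equation}\label{eq:Phi}
\Phi_z(L^{(0)}):=\Delta\big(g_{-\sigma}\hat pL^{(0)}\big)\prod_{-4J<i\le4J}\ \prod_tw\big(g_t\hat p_iL^{(i-1)}\big),
\end{equation}
where
$$
\hat p:=p\big(\alpha(z_{-J+1}\cdots z_0),\beta(z_1\cdots z_J)\big),\qquad\hat p_i:=p\big(\alpha(z_{i-1}),\beta(z_iz_{i+1})\big).
$$
In \eqref{eq:Phi}, $t$ runs over the integers $0\le t\le\log d(z_i)+1$ for which $|\tau(i,t)|\ge2h$. Here
$$
\tau(i,t):=\begin{cases}\sigma+t+\log d(z_1\cdots z_{i-1}),&i\ge1,\\ \sigma+t-\log d(z_i\cdots z_0),&i\le0,\end{cases}
$$
which is within $1$ of $s_{i-1}+t-t_0$. Since $J\ell$ is much larger than $h$, the condition on $\tau$ omits factors only when $-J<i\le J$.

Let $\mathbf e[L]$ be the standard basis of $\ell^2(\cL)$, with $\mathbf e[L]=0$ for $L\notin\cL$. Put $v^*:=z_{4J}z_{4J+1}v$, and define
\begin{align*}
Z(z)\,\mathbf e[L^{(-4J)}]&:=\Phi_z(L^{(0)})\,\mathbf e[L^{(4J)}],\\
\ba(u)&:=r^{-1/2}\sum_{j\bmod r}\iota_j\,\mathbf e[\gamma_{-4J}^{-1}L_j],\\
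\bb(v)&:=r^{-1/2}\sum_{j'\bmod r}\iota'_{j'}\,\mathbf e[z_{4J+1}vL'_{j'}].
\end{align*}
Here $\iota_j$ indicates that $\beta(\gamma_{-4J+1})+j/r$ is thin on $[0,s_{-4J+1}-T]$. Similarly $\iota'_{j'}$ indicates that $\|\alpha(v^*)+j'/r\|$ is thin on $[0,\log d(v^*)-T]$. Given the class, each of the three objects depends only on its displayed argument. We have $\|\ba\|,\|\bb\|\le1$ and $\|Z\|\le2$.

\begin{prop}\label{prop:factor}
For typical $\gamma$ in the given class, $\Psi(\gamma)=\langle Z(z)\ba(u),\bb(v)\rangle+O(\rr)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:fibre}, the inner product equals $r^{-1}\sum_j\iota_j\iota'_{j'}\Phi_z(\gamma_0^{-1}L_j)$. The sum is over the same $j$ as in $\Psi$, and $\|\alpha(\gamma)+j'/r\|$ is the reversal of $\xi_j$. Fix such a $j$, and put $x=g_{t_0}\Lambda(\xi_j)$.

By \eqref{eq:nbr}, \eqref{eq:approx} and the Lipschitz bounds for $\Delta$, the first factor in \eqref{eq:Phi} is
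\begin{equation}\label{eq:first}
\Delta(x)+O(\rr^8\rr^{-7}+e^{9h}2^{-J\ell})=\Delta(x)+O(\rr).
\end{equation}
Next, $e^{2t}d(z_iz_{i+1})^{-2}\le e^22^{-\ell}$. So the argument of the factor $(i,t)$ lies in $B_Mg_{s_{i-1}+t}\Lambda(\xi_j)$. Let $\Pi$ be the double product in \eqref{eq:Phi}. It suffices to prove that $\chi(\xi_j)=\iota_j\iota'_{j'}\Pi$ whenever $\Delta(x)\ne0$.

Assume $\Delta(x)\ne0$. By Lemma \ref{lem:local}(ii), $\xi_j$ is thin at the times $t$ with $h+T+1\le|t-t_0|\le3h-T$. If $\chi(\xi_j)=1$, it is therefore thin at all times in $[0,\log q)$ with $|t-t_0|\ge h+T+1$. Parts (i) and (iii) then give $\Pi=\iota_j=\iota'_{j'}=1$.

Conversely, suppose that $\iota_j\iota'_{j'}\Pi\ne0$. Outside the window, consecutive sampling times in $\Pi$ and $\Delta$ differ by at most $1$. So by (ii), $\xi_j$ is thin at all $t\in[s_{-4J}+T,s_{4J-1}+3T]$ with $|t-t_0|\ge h+T+1$. By (iii), it is also thin on $[0,s_{-4J}+2T]$ and on $[s_{4J-1}+2T+2,\log q)$. Hence $\chi(\xi_j)=1$.
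\end{proof}

\subsection{The Operator Bound}

Fix an even integer $k\ge40/\eps$. A coordinate of a tuple $\bL\in\cL^{2k}$ is {\bf isolated} if $D>V$ between it and every other coordinate. The tuple is {\bf degenerate} if fewer than $k$ of its coordinates are isolated. This property is invariant under the diagonal action of $\SL_2(\Z)$.

Let $\E_z$ denote expectation when the four blocks of the class are fixed, and the remaining blocks are independent with law $\mu$. The operator $\E_zZ(z)^{\otimes2k}$ preserves $\ell^2(\cO)$ for each orbit $\cO\subset\cL^{2k}$.

\begin{prop}\label{prop:op}
On every nondegenerate orbit, $\|\E_zZ(z)^{\otimes2k}\|\ll\rr^{-16}(\rr\log N)^k$.
\end{prop}

We prove this in \S\ref{sec:op}.

\section{Proofs of Theorems \ref{thm:mainr} and \ref{thm:main}}\label{sec:proofs}

\begin{prop}\label{prop:Psi}
We have $\int|\Psi|\,d\nu\ll\rr^{1/4}$.
\end{prop}

\begin{proof}[Proof, assuming Proposition \ref{prop:op}]
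Fix a class. We apply Lemma \ref{lem:rank} to $\ba^{\otimes k}$, $\bb^{\otimes k}$, $Z^{\otimes k}$, and the restriction of $\nu'$ to the class. Give $u$ and $v$ the law proportional to $d^{-2}$ on $\{y\in\cG:d(y)\le N\}$, and take $n=N^2$ and $C=2^k$. Since $d(z)^{-2}\le\prod_i2\mu(z_i)$, Lemma \ref{lem:typical} allows
$$
K\ll\rr^{-1}2^{8J}\log N\ll\rr^{-7}.
$$

We verify \eqref{eq:hyp}. Regard the matrices $A,A'$ as functions on $\cL^{2k}$. Then the left side of \eqref{eq:hyp} is $\langle\E_zZ^{\otimes2k}A,A'\rangle$. By Proposition \ref{prop:op}, the nondegenerate orbits contribute at most $\lambda\|A\|_2\|A'\|_2$, with $\lambda\ll\rr^{-16}(\rr\log N)^k$.

For the degenerate orbits we use $0\le A\le C_\ba$, which gives
$$
A(\bL_1,\bL_2)^2\le C_\ba(\bL_1,\bL_1)\,C_\ba(\bL_2,\bL_2)\qquad(\bL_1,\bL_2\in\cL^k).
$$
The right side is dominated by a mixture of laws of tuples with independent coordinates, each uniform on a translate of $\{L_j:j\bmod r\}$. Two lattices $L_j,L_{j'}$ with $D\le V$ from a given lattice satisfy $D(L_j,L_{j'})\le V^2$. So one coordinate has $D\le V$ from a given lattice with probability at most $V^4/r=r^{-1/2}$.

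In a degenerate tuple, join two coordinates when $D\le V$, and two-colour a spanning forest. This produces a set of at least $k/2$ coordinates, each joined to a coordinate outside the set. Hence
$$
\sum_{\bL\text{ degenerate}}A(\bL)^2\le4^k(2kr^{-1/2})^{k/2}\ll N^{-10}.
$$
The same holds for $A'$. Since $\|Z^{\otimes2k}\|\le4^k$, the degenerate orbits contribute less than $N^{-8}=n^{-4}$. This proves \eqref{eq:hyp}.

Now apply the lemma and sum over the classes. As $k\ge400$, we get
$$
\int|\langle Z\ba,\bb\rangle|^k\,d\nu'\ll\rr^{-41}\rr^{-4}\rr^{-8}(\rr\log N)^{k/2}\log^2N\ll\rr^{k/4}.
$$
H\"older's inequality, Proposition \ref{prop:factor} and Lemma \ref{lem:typical} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainr}]
Suppose that $N$ is large and that $(N/2,N]$ contains a set $\cE$ of $\lceil N^\eps\rceil$ exceptional multiples of $r$. By Proposition \ref{prop:main}, \eqref{eq:toPsi} and Proposition \ref{prop:Psi},
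$$
N^{2\delta-2-1/\sqrt M}\ll\frac1{|\cE|}\sum_{q\in\cE}\frac{|R(q)-R_0(q)|}{\varphi(q)}\ll\rr^{1/5}\ll N^{-\kappa_0M^{-1/3}/5}.
$$
Since $1-\delta\ll1/M$, this is impossible for large $M$. Apply this conclusion to each of $N,N/2,N/4,\dots$, and sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $q\in(N/2,N]$ with $N\ge4$. A divisor $r\in[q^\theta,q^\eps]$ lies in $[N^{\theta/2},N^\eps]$. By Theorem \ref{thm:mainr}, each such $r$ divides $O(N^{\theta/2})$ exceptional $q\le N$. Summing over $r$, and then over dyadic ranges, gives the first assertion.

Now suppose that all prime factors of $q$ are at most $q^\eps$. Either one of them is at least $q^{\eps/2}$, or we may multiply them one at a time until the product first exceeds $q^{\eps/2}$. In both cases $q$ has a divisor in $[q^{\eps/2},q^\eps]$. This gives the second assertion.
\end{proof}

\section{Expansion on Nondegenerate Orbits}\label{sec:op}

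We first record two lemmas. One says that isolated coordinates behave independently, and the other that a random block mixes each orbit.

\subsection{Joint Equidistribution}

\begin{lem}\label{lem:equi}
For each $n$ there is a $\kappa=\kappa(n)>0$ with the following property. Let $\Phi:X\to[-2,2]$ be $V^\kappa$-Lipschitz, and vanish on lattices having a nonzero vector shorter than $V^{-\kappa}$. Let $\cO\subset\cL^n$ be an orbit whose tuples have $m$ isolated coordinates. Then
$$
\frac1{|\cO|}\sum_{\bL\in\cO}\prod_{i=1}^n\Phi(\bL_i)=A\Big(\int_X\Phi\Big)^m+O_n(V^{-\kappa}),
$$
where $|A|\le2^n$, and $A=1$ if $m=n$.
\end{lem}

\begin{proof}
We may assume that $V$ is large. Apply Theorem \ref{thm:EMV} to $\mathbf x=(\Z^2,\bL)\in X^{n+1}$, with $\bL\in\cO$. The Lie algebra of $S$ is $\mathfrak{sl}_2\otimes W$, for a unital subalgebra $W\subset\R^{n+1}$. So up to central elements, $S$ is the product of the diagonal groups attached to the parts of a partition of the coordinates.

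If $D(L,L')=D$, then the orbit of $L$ under the stabilizer of $L'$ has at least $D^2$ elements. Two such coordinates in the same part would force $S\mathbf x$ to have volume $\gg D^2$. Recall that $D(L,\Z^2)>V$ for $L\in\cL$. It follows that each isolated coordinate is a part by itself.

Smooth $\Phi$ at scale $V^{-2\kappa}$, and let $\psi$ be a smooth probability density on $B(V^{-2\kappa})\Z^2$. The function $\psi\otimes\Phi^{\otimes n}$ then has Sobolev norm $V^{O_n(\kappa)}$. Its integral over $G\mathbf x$ is the left side of the claim, up to $O_n(V^{-\kappa})$. Its integral over $S\mathbf x$ is $A(\int\Phi)^m$, with $A$ as stated. Taking $\kappa$ small proves the lemma.
\end{proof}

\subsection{The Gap for One Block}

\begin{lem}\label{lem:gap}
Let $\SL_2(\Z)$ act transitively on a finite set through a congruence quotient. On functions of mean zero, the operator $f\mapsto\sum_y\mu(y)f(y^{-1}\cdot)$, summed over blocks, has norm at most $\vartheta_M$. Here $\vartheta_M$ is independent of the action, and tends to $0$ as $M\to\infty$.
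\end{lem}

\begin{proof}
Mark $n\asymp\sqrt\ell$ pairs of consecutive digits in the block, separated by even gaps of at least $n$ digits. Condition on all the unmarked digits.

Write the block as $y'sy''$, where $s$ is a marked pair. Each of the two factors of $1/\mu=d(c+d)$ is a quantity independent of $s$, multiplied by $(\alpha,1)\,s\,(\beta,1)^t$. Here $\alpha,\beta\in[0,1]$ depend on $y'$ and $y''$. Changing the other marked pairs moves $\alpha$ and $\beta$ by $O(2^{-n})$. So the conditional law of the marked pairs is within $O(n2^{-n})$ of a product measure in total variation. Each factor of this product gives mass at least an absolute constant to each of $m_1m_1$, $m_1m_2$ and $m_2m_1$.

The quotients $(m_1m_1)^{-1}m_1m_2=\sm1101$ and $(m_1m_1)^{-1}m_2m_1=\sm0{-1}12$ generate $\SL_2(\Z)$. By Selberg's theorem, each factor therefore acts with norm at most $1-\kappa$, for an absolute $\kappa>0$. We may take $\vartheta_M=(1-\kappa)^n+O(n2^{-n})$.
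\end{proof}

\subsection{Proof of Proposition \ref{prop:op}}

Let $\Omega$ be the space of triples $(y,y',\bL)$, where $y,y'$ are blocks and $\bL\in\cO$. Give it the product of $\mu$, $\mu$ and the uniform measure. Let $P$ be the projection onto constants in $L^2(\Omega)$. Define
$$
\cM f(y,y',\bL):=\sum_{y''}\mu(y'')\,\varpi(y,y',y'';\bL)\,f(y',y'',y'^{-1}\bL),
$$
where
$$
\varpi(y,y',y'';\bL):=\prod_{i=1}^{2k}\ \prod_{0\le t\le\log d(y')+1}w\big(g_t\,p(\alpha(y),\beta(y'y''))\,\bL_i\big).
$$
Let $\cM_0$ be the same operator with $\varpi$ replaced by $1$. Both are contractions. Lemma \ref{lem:gap} gives $\|\cM_0^3-P\|\le\vartheta_M$.

{\bf Step 1: the weights are a small perturbation.} Let $\eta$ be the mean of $1-\varpi$. Apply Lemma \ref{lem:equi} with $n=1$ to each factor $w$, and use dominated convergence in the blocks. For large $N$, uniformly in $\cO$, we get $\eta\ll k\ell/M$.

Let $\|f\|=1$, and write $f=f_1+f_2$, where $f_1$ is the part on which $|f|\le A$. Then $\|(\cM_0^3-\cM^3)f_1\|\le A\sqrt{3\eta}$. Also
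$$
\|(\cM_0^3-\cM^3)f_2\|\le\big\|\cM_0^3|f_2|\big\|\le\|f_2\|_{L^1}+\vartheta_M\le A^{-1}+\vartheta_M .
$$
Take $A=M^{1/4}$. For $M$ large in terms of $k$, it follows that
\begin{equation}\label{eq:PQ}
\cM^3=P+Q,\qquad\|Q\|\le e^{-k}.
\end{equation}

{\bf Step 2: reduction to constant test functions.} Passing from $(z_{i-1},z_i,\bL^{(i-1)})$ to $(z_i,z_{i+1},\bL^{(i)})$ is one step of $\cM_0$. The weight \eqref{eq:Phi}, multiplied over the $2k$ coordinates, therefore defines the operator
$$
\mathcal T:=\cM^{3J}\,\mathcal C\,\cM^{3J}.
$$
Here $\mathcal C$ performs the steps $-J<i\le J$, with their weights and the factors $\Delta$. So $\|\mathcal C\|\le4^k$.

The four blocks of the class have probability $\gg\rr^{32}$. Testing $\mathcal T$ on functions supported on these blocks shows that the norm in the proposition is $\ll\rr^{-16}\|\mathcal T\|$.

By \eqref{eq:PQ},
$$
\cM^{3J}=Q^J+\sum_{0\le j<J}Q^jP\cM^{3(J-1-j)}=Q^J+\sum_{0\le j<J}\cM^{3(J-1-j)}PQ^j .
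$$
Use the first expansion on the left of $\mathcal C$ and the second on the right. Since $\|Q^J\|\le\rr^k$,
\begin{equation}\label{eq:T}
\|\mathcal T\|\ll\rr^k+\max_{0\le a,a'\le3J}\big|\langle1,\cM^a\,\mathcal C\,\cM^{a'}1\rangle\big| .
\end{equation}

{\bf Step 3: the constant terms.} The inner product in \eqref{eq:T} equals
$$
\E\ \frac1{|\cO|}\sum_{\bL\in\cO}\prod_{i=1}^{2k}\Phi(\bL_i).
$$
The expectation is over independent blocks $z_{-J-a},\dots,z_{J+a'+1}$ with law $\mu$. The function $\Phi$ is \eqref{eq:Phi} with the product restricted to $-J-a<i\le J+a'$.

Let $\kappa=\kappa(2k)$ be as in Lemma \ref{lem:equi}, and put $\kappa'=\eps\kappa/100$. By \eqref{eq:moment}, we have $\prod d(z_i)\le N^{\kappa'}$ except with probability $N^{-\kappa'/2}e^{O(J\ell)}\ll\rr^k$. Fix blocks obeying this bound. Then $\Phi$ has $O(\log N)$ factors, and each matrix applied to $L^{(0)}$ has norm at most $e^{O(J+h)}N^{2\kappa'}$. Since $w$ has compact support and $V^\kappa\ge N^{12\kappa'}$, the hypotheses of Lemma \ref{lem:equi} hold.

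To compute $\int\Phi$, make the measure-preserving substitution
$$
x=g_{-\sigma}\,p\big(\alpha(z_{-J-a}\cdots z_0),\beta(z_1\cdots z_{J+a'+1})\big)L^{(0)} .
$$
Apply \eqref{eq:frame} and \eqref{eq:approx} to the word $z_{-J-a}\cdots z_{J+a'+1}$. As in \eqref{eq:first}, the first factor of $\Phi$ is $\Delta(x)+O(\rr)$. Each remaining factor has the form $w(pg_\tau x)$, where $p\in B_M$ and $|\tau|\ge2h-1$ do not depend on $x$. Grouping these factors and those in $\Delta$ by the sign of the time, we find
$$
\Phi=U^-(g_{-h}x)\,(F-F^\flat)(x)\,U^+(g_hx)+O(\rr).
$$
The functions $U^\pm$ satisfy the hypotheses of Lemma \ref{lem:centre}. Indeed, the backward flow does not expand the lower triangular group, and the forward flow does not expand the upper triangular group. Hence $\int\Phi\ll\rr\log N$.

The tuples in $\cO$ have at least $k$ isolated coordinates. So Lemma \ref{lem:equi} bounds the inner product by
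$$
O\big((\rr\log N)^k+V^{-\kappa}+\rr^k\big)=O\big((\rr\log N)^k\big).
$$
Together with \eqref{eq:T}, this proves Proposition \ref{prop:op}, and with it Theorems \ref{thm:main} and \ref{thm:mainr}. \qed

\end{document}
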